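\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hg}{\widehat{g}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\hess}{\mathrm{Hess}}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\title[Definite four-manifolds with large volume]{Rigidity and finiteness for definite four-manifolds with more than a third of the maximal volume}
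\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp volume pinching theorem for definite four-manifolds under a lower Ricci curvature bound. If a complete definite four-manifold of finite topological type has non-negative Ricci curvature and asymptotic volume ratio greater than $1/3$, then it is homeomorphic to $\R^4$ or to $T^*\S^2$. If the ratio is greater than $1/2$, then it is homeomorphic to $\R^4$. Both constants are optimal. We also show that, for each $v>1/3$, closed definite four-manifolds with $\ric\ge 3g$ and volume at least $v\vol(\S^4)$ have finitely many homeomorphism types. The proofs combine the sharp gradient estimate for the Green function with a Bochner inequality for one-forms with values in a line bundle.
\end{abstract}

\maketitle

\section{Introduction}

Under a lower Ricci curvature bound, almost maximal volume forces standard topology. This was proved by Perelman \cite{Pe94} and strengthened to a diffeomorphism statement by Cheeger--Colding \cite{CC97}. The volume deficit can also be read from the Green function. Starting from the sharp gradient estimates of Colding \cite{Col12} and Manea \cite{Man25}, Kim--Park \cite{KP26} recently bounded it by an average of the gradient deficit and deduced a sphere theorem. All of these topological conclusions require a very small deficit, as do the explicit estimates of Munn \cite{Mu10}.

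In this paper we ask how large the deficit can really be in dimension four. Let $(M^4,g)$ be a complete connected noncompact manifold with $\ric\ge0$, and suppose that its asymptotic volume ratio
\begin{equation*}
\theta=\lim_{r\to\infty}\frac{\vol(B_r(p))}{\pi^2r^4/2}
\end{equation*}
is positive. By Bru\`e--Pigati--Semola \cite{BPS24}, the cross-sections of the tangent cones at infinity are homeomorphic to a spherical space form. Honda--Mondino \cite{HM26} showed that these cones are homeomorphic to $\R^4$ when $\theta>1/2$. Huang--Huang \cite{HH25} restricted the fundamental group of $M$, and An--Yoon \cite{AY26} proved that $M$ is homeomorphic to $\R^4$ if it is contractible. None of these results controls $H_2(M)$, which can be very large. Indeed, Perelman \cite{Pe97} constructed metrics of positive Ricci curvature on $\#_k\CP^2$ with diameter one and volume bounded below independently of $k$, and Menguy \cite{Me00} used this construction to obtain examples with $\theta>0$ and infinite topological type.

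We call an oriented four-manifold \emph{definite} if, after possibly reversing its orientation, $x\cdot x\ge0$ for every $x\in H_2(M;\Z)$. We always use such an orientation, and we allow $H_2(M)=0$. A manifold has \emph{finite topological type} if it is diffeomorphic to the interior of a compact manifold with boundary. We prove two main theorems for definite manifolds, one in the open case and one in the closed case. The first determines the two largest critical values of $\theta$.

\begin{theorem}[Sharp topological rigidity]\label{thm:open}
Let $(M^4,g)$ be a complete noncompact definite manifold of finite topological type with $\ric\ge0$.
\begin{enumerate}
\item If $\theta>1/2$, then $M$ is homeomorphic to $\R^4$.
\item If $\theta>1/3$, then $M$ is homeomorphic to $\R^4$ or to $T^*\S^2$.
\end{enumerate}
\end{theorem}

Neither constant can be lowered. The Eguchi--Hanson metric on $T^*\S^2$ has $\theta=1/2$. The Gibbons--Hawking metrics with three centers \cite{GH78} are Ricci-flat, definite and of finite topological type, and they have $\theta=1/3$ and $b_2=2$.

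Definiteness is automatic for two classical families of metrics.

\begin{corollary}\label{cor:kahler}
Let $(M^4,g)$ be a complete noncompact oriented manifold of finite topological type with $\ric\ge0$. If $g$ is K\"ahler or half conformally flat, then both conclusions of Theorem \ref{thm:open} hold.
\end{corollary}

The main step towards Theorem \ref{thm:open} is the following inequality, which does not require finite topological type.

\begin{theorem}[Volume bound by self-intersection]\label{thm:square}
Let $(M^4,g)$ be a complete noncompact definite manifold with $\ric\ge0$. If $x\in H_2(M;\Z)$ and $x\cdot x\neq0$, then
\begin{equation*}
\theta\le\frac{x\cdot x}{3}.
\end{equation*}
In particular, if $\CP^2$ is a connected summand of $M$, then $\theta\le1/3$.
\end{theorem}

The Bochner formula for two-forms contains the Weyl tensor, so it cannot be applied directly to the harmonic form representing $x$. We regard this form instead as the curvature of a line bundle, and apply the Bochner formula to the derivative of a harmonic section. Only the Ricci tensor and the curvature of the bundle then appear. If the harmonic form is self-dual, its squared $L^2$ norm is $x\cdot x$, and the sharp Sobolev inequality gives the estimate. We prove self-duality on the conformal blow-up by the Green function, which was used for closed Einstein manifolds in \cite{GM25,KP26}. Colding's gradient estimate shows that the negative part of the Ricci tensor of the blow-up lies in $L^2$.

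Our second main result concerns closed manifolds.

\begin{theorem}[Topological finiteness]\label{thm:closed}
For every $v>1/3$ there is a number $N(v)$ such that every closed connected definite manifold $(M^4,g)$ with
\begin{equation*}
\ric\ge3g\quad\text{and}\quad\vol(M,g)\ge v\vol(\S^4)
\end{equation*}
satisfies $b_2(M)\le N(v)$. Such manifolds have only finitely many homeomorphism types.
\end{theorem}

Thus metrics with $\ric\ge3g$ on Perelman's manifolds $\#_k\CP^2$ have volume at most $(\frac13+o(1))\vol(\S^4)$ as $k\to\infty$. The closest earlier result is due to Gursky--LeBrun \cite{GL98}. Their estimate of the Yamabe invariant bounds this volume by $\frac{k+8}{12}\vol(\S^4)$, which improves on Bishop's inequality only for $k\le3$.

The strategy of testing a solution of a twisted first-order equation against a conformally invariant inequality comes from \cite{GL98}; see \cite{GKS18} for a related gap theorem in Yang--Mills theory. The operator that we use is the deformation operator of a reducible instanton, as in Fintushel--Stern \cite{FS84}. On a definite manifold its index does not depend on $b_2$.

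Our arguments do not settle the indefinite case. We also do not know whether finite topological type can be dropped from Theorem \ref{thm:open}, or whether $1/3$ is optimal in Theorem \ref{thm:closed}.

\subsection*{Organization of the paper}
Section \ref{sec:square} contains the Bochner inequality, the analysis of $L^2$ harmonic forms, and the proof of Theorem \ref{thm:square}. In Section \ref{sec:open} we bound the fundamental group of the end and prove Theorem \ref{thm:open} and Corollary \ref{cor:kahler}. Theorem \ref{thm:closed} is proved in Section \ref{sec:closed}.

\section{Volume bound by self-intersection}\label{sec:square}

Integrals are taken with respect to the Riemannian volume, and forms are normed so that $\omega\wedge*\omega=|\omega|^2\,dV$. We write
\begin{equation*}
S=2\vol(\S^4)^{1/2}=\frac{4\sqrt2\,\pi}{\sqrt3}
\end{equation*}
for the Euclidean Sobolev constant. We will use the following standard fact. Suppose that $u\ge0$ and $V$ are continuous, and that on $\{u>0\}$ the function $u$ is smooth and satisfies $-\Delta u\le Vu$. Testing with $\chi^2(u-\ve)_+$ and letting $\ve\to0$ shows that $u\in H^1_{\mathrm{loc}}$ and
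\begin{equation}\label{eq:cacc}
\int|\nabla(\chi u)|^2\le\int\left(V\chi^2+|\nabla\chi|^2\right)u^2
\end{equation}
for every compactly supported Lipschitz function $\chi$.

\subsection{A Bochner inequality for twisted one-forms}
Let $(M^4,g)$ be oriented, and let $L$ be a Hermitian line bundle with a unitary connection $\nabla$ of curvature $F=-2\pi i\omega$. On $L$-valued forms, $d$ and $d^*$ denote the operators coupled to $\nabla$, and $d^-a$ is the anti-self-dual part of $da$. In an orthonormal frame, set $\cF(a)_j=\sum_iF_{ij}a_i$.

\begin{lemma}\label{lem:bochner}
\begin{enumerate}
\item If $d^*\omega=0$ and $\nabla^*\nabla s=0$, then $a=\nabla s$ satisfies
\begin{equation}\label{eq:weitz}
\nabla^*\nabla a+\ric(a)+2\cF(a)=0.
\end{equation}
\item Suppose that $\omega$ is self-dual and $\ric\ge\lambda g$. If $a$ is an $L$-valued one-form with $d^*a=0$ and $d^-a=0$, then $u=|a|^{2/3}$ satisfies
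\begin{equation}\label{eq:sub}
-\Delta u+\frac{2\lambda}{3}u\le\frac{S}{\sqrt3}|\omega|u\quad\text{on }\{u>0\}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Commuting derivatives gives
\begin{equation*}
(dd^*+d^*d)a=\nabla^*\nabla a+\ric(a)+\cF(a).
\end{equation*}
In case (1) we have $d^*a=0$ and $d^*da=d^*(Fs)=-\cF(a)$. In case (2) both $da$ and $F$ are self-dual, so $d^*da=-*dda=-*(F\wedge a)=-\cF(a)$. Hence \eqref{eq:weitz} holds in both cases.

In case (2) we also have a refined Kato inequality (cf.\ \cite{CGH00}). For a unit covector $\xi$, the map $\sigma_\xi(b)=(\langle b,\xi\rangle,\sqrt2(\xi\wedge b)^-)$ is an isometry, and the equations for $a$ say that $\sum_i\sigma_{e_i}(\nabla_ia)=0$. Therefore $|\nabla_1a|^2\le3\sum_{i\ge2}|\nabla_ia|^2$ in every orthonormal frame, and
\begin{equation*}
|\nabla|a||^2\le\tfrac34|\nabla a|^2.
\end{equation*}
Since $F$ is self-dual, the operator norm of $\cF$ is $|F|/\sqrt2=\sqrt2\pi|\omega|$. Thus \eqref{eq:weitz} gives, where $a\neq0$,
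\begin{equation*}
|a|\Delta|a|-\tfrac13|\nabla|a||^2\ge\left(\lambda-2\sqrt2\pi|\omega|\right)|a|^2.
\end{equation*}
The left-hand side equals $\frac32|a|^{4/3}\Delta u$, and $4\sqrt2\pi/3=S/\sqrt3$.
\end{proof}

\subsection{The Green-function blow-up and $L^2$ harmonic forms}
For the rest of this section, $(M^4,g)$ is complete and oriented with $\ric\ge0$ and $\theta>0$. Then $\pi_1(M)$ is finite \cite{An90}, and the sharp Sobolev inequality of Balogh--Krist\'aly \cite{BK23} reads
\begin{equation}\label{eq:sob}
S\sqrt\theta\,\norm{u}_4^2\le\int_M|\nabla u|^2\quad\text{for compactly supported }u\in H^1.
\end{equation}
Fix $p\in M$ and write $r=d(p,\cdot)$. Let $G$ be the minimal positive solution of $-\Delta G=4\pi^2\delta_p$. We have $r^{-2}\le G\le Cr^{-2}$, with $C$ independent of $p$ \cite{LY86}. By Kato's inequality and exhaustion, the connection Laplacian of a Hermitian line bundle and the Hodge Laplacian on one-forms both have Green kernels whose norms are bounded by the scalar Green kernel.

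On $M\setminus\{p\}$, set
\begin{equation}\label{eq:B}
f=-\log G,\qquad B=\hess f+df\otimes df-\tfrac12|\nabla f|^2g,\qquad\hg=G^2g.
\end{equation}
Since $\Delta f=|\nabla f|^2$, the Bochner formula and the conformal transformation law for the Ricci tensor give
\begin{equation}\label{eq:identities}
\Delta|\nabla f|^2=2|B|^2+2\ric(\nabla f,\nabla f),\qquad\ric_{\hg}=\ric+2B.
\end{equation}
Colding's estimate $|\nabla G^{-1/2}|\le1$ from \cite{Col12} is equivalent to $|\nabla f|^2\le4G$.

\begin{lemma}\label{lem:mass}
If $w$ is a smooth superharmonic function on $M\setminus\{p\}$ with $0\le w\le G$, then $\Delta w$ is integrable on $M\setminus\{p\}$. In particular, $B\in L^2(M)$.
\end{lemma}

\begin{proof}
Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. The integral of $|\nabla G|$ over each regular level set of $G$ is $4\pi^2$. By the coarea formula,
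\begin{equation*}
\int_Mw\,|\Delta(\zeta(G/t))|\le\frac Ct\int_{\{t<G<2t\}}|\nabla G|^2=4\pi^2C\quad\text{for all }t>0.
\end{equation*}
Testing $-\Delta w\ge0$ against $\zeta(G/t)-\zeta(tG)$ and letting $t\to0$ proves the first assertion. For the second, take $w=G-\frac14|\nabla f|^2$ and use \eqref{eq:identities}.
\end{proof}

Let $\cH$ be the Hilbert space of closed and coclosed real two-forms in $L^2(M)$.

\begin{proposition}\label{prop:exact}
If $\eta\in\cH$ is exact, then $\eta=0$.
\end{proposition}

\begin{proof}
Suppose that $\eta=d\mu\neq0$. We have no control on the growth of $\mu$, so we use it to define connections. For $0<t\le1$, equip the trivial line bundle with $\nabla^t=d+it\mu$, which has curvature $F_t=it\eta$. Let $h_t$ solve $(\nabla^t)^*\nabla^th_t=4\pi^2\delta_p$ with $|h_t|\le G$, and set
\begin{equation*}
s_t=h_t/G,\qquad a_t=\nabla^ts_t,\qquad U_t=|a_t|_g.
\end{equation*}
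Then $|s_t|\le1$, and $s_t$ is a harmonic section on $(M\setminus\{p\},\hg)$. We have $a_t\not\equiv0$, because $s_t\not\equiv0$ and $F_t\not\equiv0$. Moreover $\Delta(G(1-|s_t|^2))=-2GU_t^2$, so Lemma \ref{lem:mass} gives
\begin{equation}\label{eq:GU}
\int_Mr^{-2}U_t^2\le\int_MGU_t^2<\infty.
\end{equation}

The form $\eta$ is also coclosed for $\hg$, so $a_t$ satisfies \eqref{eq:weitz} with respect to $\hg$. We have $|a_t|_{\hg}=U_t/G$ and $\Delta_{\hg}(U_t/G)=G^{-3}\Delta U_t$. Hence \eqref{eq:identities} and Kato's inequality imply
\begin{equation*}
-\Delta U_t\le VU_t\quad\text{on }\{U_t>0\},\qquad V=C(|B|+|\eta|)\in L^2(M),
\end{equation*}
with $V$ independent of $t$. Choose a compact set $K\subset M\setminus\{p\}$ with $\norm{V}_{L^2(M\setminus K)}\le\frac12S\sqrt\theta$. Let $\psi$ be a smooth function that vanishes on $K$ and equals one outside a compact set $K'\subset M\setminus\{p\}$. Let $\chi_R$ be a cutoff function supported in $\{1/R\le r\le2R\}$ and equal to one on $\{2/R\le r\le R\}$, with $|\nabla\chi_R|\le C/r$. We apply \eqref{eq:cacc} with $\chi=\psi\chi_R$ and absorb the potential term by \eqref{eq:sob}. The terms containing $\nabla\chi_R$ tend to zero as $R\to\infty$ by \eqref{eq:GU}. This gives $\norm{\psi U_t}_4\le C\norm{U_t}_{L^2(K')}$, and so
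\begin{equation}\label{eq:tight}
0<m_t:=\norm{a_t}_{L^4(M)}\le C\norm{a_t}_{L^4(K')},
\end{equation}
with $C$ independent of $t$.

The coupled exterior derivative of $a_t$ is $F_ts_t$. Integrating by parts and using $d^*\eta=0$, we obtain
\begin{equation*}
\int_M\chi_R|F_ts_t|^2\le C\int_M|F_t||a_t|^2+C\int_M|\nabla\chi_R||F_t||a_t|.
\end{equation*}
The last term tends to zero as $R\to\infty$, since $\norm{\nabla\chi_R}_4$ is bounded and $F_t\in L^2$. Therefore
\begin{equation}\label{eq:almostclosed}
\norm{F_ts_t}_2^2\le Ct\,m_t^2.
\end{equation}
By interior estimates for \eqref{eq:weitz}, along a sequence $t\to0$ the forms $a_t/m_t$ converge smoothly on compact subsets of $M\setminus\{p\}$ to a complex one-form $a\in L^4(M)$. This form is coclosed for $\hg$, closed by \eqref{eq:almostclosed}, and nonzero by \eqref{eq:tight}.

Since $\pi_1(M\setminus\{p\})$ is finite, we can write $a=d\varphi$, and then $\Delta(G\varphi)=0$ on $M\setminus\{p\}$. A point is removable for $W^{1,4}$, and $d\varphi\in L^4(M)$. The Poincar\'e inequality thus bounds the mean oscillation of $\varphi$ on all balls by a constant. Comparing concentric balls of dyadic radii, we see that the average of $|\varphi|$ over $B_R(p)$ is at most $C(1+|\log R|)$. The mean value inequality now gives
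\begin{equation*}
|G\varphi|\le Cr^{-2}(1+|\log r|).
\end{equation*}
It follows that the distribution $\Delta(G\varphi)$ is a multiple of $\delta_p$. So, for some constant $c$, the function $G\varphi-cG$ is harmonic on $M$ and tends to zero at infinity. Hence $\varphi=c$ and $a=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:hodge}
Let $\alpha$ be a closed two-form with compact support. There is a smooth one-form $\beta$ such that $d^*\beta=0$, $|\beta|\le C(1+r)^{-2}$, and
\begin{equation*}
\omega_\alpha:=\alpha+d\beta\in\cH,\qquad\int_M\omega_\alpha\wedge\omega_\alpha=\int_M\alpha\wedge\alpha.
\end{equation*}
If $M$ is definite, then $\omega_\alpha$ is self-dual.
\end{proposition}

\begin{proof}
Solve $(dd^*+d^*d)\beta=-d^*\alpha$ using the Green kernel. Then $|\beta|\le C(1+r)^{-2}$, and $\beta$ depends linearly on $\alpha$. Write $A_R=B_{2R}(p)\setminus B_R(p)$. Integrating the Bochner formula against a cutoff gives $\int_{A_R}|\nabla\beta|^2\le CR^{-2}$ for large $R$, so $\nabla\beta\in L^2$. The function $d^*\beta$ is harmonic and lies in $L^2$, hence vanishes. It follows that $\omega_\alpha\in\cH$. Cutting off $\beta$ on $A_R$ shows that $d\beta$ is an $L^2$ limit of differentials of compactly supported forms. This proves the integral identity, and it shows that $\langle\eta,\omega_\alpha\rangle_{L^2}=\langle\eta,\alpha\rangle_{L^2}$ for all $\eta\in\cH$.

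If $\eta\in\cH$ is orthogonal to every $\omega_\alpha$, then $*\eta$ is exact by Poincar\'e duality, and $\eta=0$ by Proposition \ref{prop:exact}. Thus the forms $\omega_\alpha$ are dense in $\cH$. When $M$ is definite, we conclude that $\int_M\eta\wedge\eta\ge0$ for all $\eta\in\cH$. The anti-self-dual part of $\omega_\alpha$ belongs to $\cH$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
We may assume that $\theta>0$. The Poincar\'e dual of $x$ in $H^2_c(M;\Z)$ determines a Hermitian line bundle $L$ with a trivialization outside a compact set. Choose a unitary connection $\nabla^0$ that is trivial outside a compact set, and let $-2\pi i\alpha$ be its curvature. Let $\beta$ and $\omega=\omega_\alpha$ be given by Proposition \ref{prop:hodge}. Then $\nabla=\nabla^0-2\pi i\beta$ has self-dual curvature $F=-2\pi i\omega$, and $\norm{\omega}_2^2=x\cdot x>0$.

Let $s_0$ be a smooth section equal to $1$ near infinity. Since $d^*\beta=0$, near infinity we have
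\begin{equation*}
|\nabla s_0|=2\pi|\beta|=O(r^{-2}),\qquad\nabla^*\nabla s_0=4\pi^2|\beta|^2s_0=O(r^{-4}).
\end{equation*}
The Green kernel gives a solution of $\nabla^*\nabla s_1=-\nabla^*\nabla s_0$ with $|s_1|=O(r^{-2}\log r)$. By the Caccioppoli inequality, $\int_{A_R}|\nabla s_1|^2\to0$. Hence $s=s_0+s_1$ is harmonic, $|s|\to1$ at infinity, and $a=\nabla s$ satisfies $\int_{A_R}|a|^2\le C$. We have $d^*a=0$, and $da=Fs$ is self-dual. Also $a\not\equiv0$, since a bundle with $F\not\equiv0$ has no nonzero parallel section.

Set $u=|a|^{2/3}$. Let $\chi$ be a cutoff function equal to one on $B_R(p)$ and supported in $B_{2R}(p)$, with $|\nabla\chi|\le C/R$. H\"older's inequality gives $\int|\nabla\chi|^2u^2\le CR^{-2/3}$. Combining \eqref{eq:sub} for $\lambda=0$ with \eqref{eq:cacc} and \eqref{eq:sob}, we find
\begin{equation*}
S\left(\sqrt\theta-\frac{\norm{\omega}_2}{\sqrt3}\right)\norm{\chi u}_4^2\le CR^{-2/3}.
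\end{equation*}
Since $u\not\equiv0$, letting $R\to\infty$ gives $3\theta\le\norm{\omega}_2^2=x\cdot x$.
\end{proof}

\section{Topological rigidity of open manifolds}\label{sec:open}

In this section $(M^4,g)$ is complete and oriented with $\ric\ge0$ and $\theta>0$, and $M$ is the interior of a compact manifold $X$. By the splitting theorem $M$ has one end, so $Y=\partial X$ is connected. We fix a closed neighborhood $E\cong Y\times[0,\infty)$ of infinity and a point $p\notin E$.

\subsection{The fundamental group of the end}
A cover of $E$ need not extend over $M$, so Bishop's inequality does not apply to it. We use an approximate form of Colding's gradient estimate instead.

\begin{proposition}\label{prop:end}
If $Y$ has a connected cover of finite degree $k$, then $k\theta\le1$.
\end{proposition}

\begin{proof}
Let $E'\to E$ be the corresponding Riemannian cover. Every closed oriented three-manifold bounds, so we can attach a compact manifold $K$ to $E'$ and extend the metric. We obtain a complete connected manifold $M'$ with $\ric\ge0$ outside $K$. Let $r$ and $G_0$ denote the pullbacks to $E'$ of $d(p,\cdot)$ and of the Green function of $M$ with pole $p$. Then $G_0$ is harmonic, the flux of $-\nabla G_0$ towards infinity is $4\pi^2k$, and by \cite{CM97}
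\begin{equation}\label{eq:G0}
r^2G_0\to1/\theta\quad\text{as }r\to\infty.
\end{equation}
Using $G_0$ as a barrier, we see that $M'$ has minimal positive Green functions and that they are $O(r^{-2})$ at infinity.

We claim that every positive harmonic function $h$ on $M'$ is constant. The sum of $h$ over the fibers is a positive harmonic function on $E$. After cutting it off near $\partial E$ and adding a bounded Green potential, we get a harmonic function on $M$ that is bounded below, hence constant. So $h$ is bounded. On $E'$ the function $|\nabla h|$ is subharmonic, and it tends to zero by the Cheng--Yau estimate. The maximum principle gives $|\nabla h|\le CG_0\le Cr^{-2}$.

Let $h_1\le\dots\le h_k$ be the values of $h$ on the fibers, regarded as Lipschitz functions on $E$, and extend them to Lipschitz functions on $M$. Since $|\nabla h_i|\le C(1+r)^{-2}$, the Poincar\'e inequality shows that the mean oscillation of $h_i$ on $B_R(p)$ is $O(R^{-1})$. Together with the gradient bound, this implies that $h_i$ has a limit $c_i$ at infinity. If $c_1<c_k$, choose $c\in(c_1,c_k)$ different from every $c_i$. For large $T$, the sets $\{h<c\}$ and $\{h>c\}$ then disconnect the preimage of $Y\times[T,\infty)$, which is connected. Thus $h$ has a limit at infinity, and the claim follows from the maximum principle.

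Now let $G$ be the Green function of $M'$ with $-\Delta G=4\pi^2\delta_q$, and put $f=-\log G$. By the claim and the Harnack inequality, $\sup_K|\nabla f|\to0$ as $q\to\infty$. The first identity in \eqref{eq:identities} therefore shows that $w=|\nabla f|^2-4G$ satisfies
\begin{equation*}
\Delta w\ge-\ve_q1_K\quad\text{on }M'\setminus\{q\},\qquad\text{where }\ve_q\to0\text{ as }q\to\infty.
\end{equation*}
The expansion of $G$ at its pole gives $w=o(G)$ at $q$, and the Cheng--Yau estimate gives $w\to0$ at infinity. Let $\phi$ be the Green potential of a fixed compactly supported smooth function that is at least $1_K$. Applying the maximum principle to $w-\ve_q\phi-\delta G$ and letting $\delta\to0$, we obtain $w\le\ve_q\phi\le C\ve_qr^{-2}$ on $E'$, with $C$ independent of $q$. For $b=G^{-1/2}$ this implies
\begin{equation*}
|\nabla b|\le1+\tau\frac br\quad\text{on }E'\setminus\{q\},\qquad\tau=(C\ve_q)^{1/2}.
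\end{equation*}
Take $q$ so far out that $\tau<1$. Integrating along lifts of the outer parts of minimizing geodesics from $p$ gives $b\le r/(1-\tau)+O(r^\tau)$. By \eqref{eq:G0}, for every $c<(1-\tau)^2\theta$ the harmonic function $G-cG_0$ is positive near infinity. It also tends to zero there, so its flux $4\pi^2(1-ck)$, computed on a small regular level set, is non-negative. Hence $(1-\tau)^2\theta k\le1$, and we let $q\to\infty$.
\end{proof}

\subsection{The classification}
We use Donaldson's theorem \cite{Do87}: the intersection form of a closed smooth definite four-manifold is diagonalizable over $\Z$.

\begin{proof}[Proof of Theorem \ref{thm:open}]
Assume that $\theta>1/3$. By geometrization, $\pi_1(Y)$ is residually finite \cite{He87,MT14}. If it had at least three elements, it would have a finite quotient of order at least three, contrary to Proposition \ref{prop:end}. So $|\pi_1(Y)|\le2$, and geometrization shows that $Y$ is diffeomorphic to $\S^3$ or $\RP^3$. If $\theta>1/2$, then Proposition \ref{prop:end} leaves only $\S^3$.

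The universal cover of $M$ is a finite cover with one end, so $\pi_1(Y)\to\pi_1(X)$ is onto. If $\pi_1(X)$ were nontrivial, then $Y=\RP^3$ and the generator $z$ of $H^1(Y;\Z_2)$ would extend over $X$. This is impossible, since $\langle z^3,[\RP^3]\rangle\neq0$. Thus $X$ is simply connected and $H_2(X;\Z)$ is free. By Theorem \ref{thm:square},
\begin{equation}\label{eq:nounit}
x\cdot x\neq1\quad\text{for every }x\in H_2(X;\Z).
\end{equation}

Suppose first that $Y=\S^3$. Attaching a ball to $X$ gives a closed simply connected definite manifold. By Donaldson's theorem and \eqref{eq:nounit} it has $H_2=0$, so it is homeomorphic to $\S^4$ \cite{Fr82}. Since $M$ is the complement of a point in this manifold, $M$ is homeomorphic to $\R^4$.

Suppose next that $Y=\RP^3$. The intersection form of $X$ is then positive definite with determinant $|H_1(Y;\Z)|=2$. Let $D$ be the disk bundle over $\S^2$ with Euler number $2$. Since $\RP^3$ has an orientation-reversing diffeomorphism, we can form a closed manifold $X\cup_YD$ oriented compatibly with both pieces. It is positive definite, so its intersection lattice has an orthonormal basis $e_1,\dots,e_n$. We may assume that the zero section of $D$ represents $e_1+e_2$. The orthogonal complement of this class is
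\begin{equation*}
\Lambda=\Z(e_1-e_2)\oplus\Z e_3\oplus\dots\oplus\Z e_n.
\end{equation*}
The sublattice $H_2(X;\Z)\subset\Lambda$ has the same rank and determinant as $\Lambda$, so the two coincide. By \eqref{eq:nounit}, $n=2$. Hence $X$ and $D$ have the same boundary and the same intersection form.

By Boyer \cite{Bo86}, compact simply connected four-manifolds with a given intersection form and a given rational homology sphere as boundary are determined up to homeomorphism by the Kirby--Siebenmann invariant and a double coset of isometries of the linking form. Here both manifolds are smooth, and $H_1(Y;\Z)=\Z_2$ has no nontrivial automorphism. So $X$ is homeomorphic to $D$, whose interior is diffeomorphic to $T^*\S^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kahler}]
We may assume that $\theta>0$. Use the complex orientation in the K\"ahler case, and an orientation with $W^+=0$ in the other case. The curvature term $\frac13\mathrm{scal}-2W^+$ in the Bochner formula for self-dual two-forms is then non-negative. A self-dual form in $\cH$ is therefore parallel, hence zero. By Proposition \ref{prop:hodge}, $\int_M\alpha\wedge\alpha\le0$ for every closed compactly supported two-form $\alpha$. Thus $M$ is definite, and Theorem \ref{thm:open} applies.
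\end{proof}

\section{Topological finiteness for closed manifolds}\label{sec:closed}

Let $(M^4,g)$ satisfy the assumptions of Theorem \ref{thm:closed}. In this section $C$ denotes a constant depending only on $v$. By Bishop--Gromov comparison, $\vol(B_r(x))$ is comparable to $r^4$ for $r\le\pi$. The Sobolev inequality of Ilias \cite{Il83} gives
\begin{equation}\label{eq:ilias}
S\sqrt v\,\norm{u}_4^2\le Q(u):=\int_M\left(|\nabla u|^2+2u^2\right).
\end{equation}
For a Lipschitz function $V\ge0$, let $T_V$ be the compact non-negative operator on the Hilbert space $(H^1(M),Q)$ with quadratic form $\int_MVu^2$. We also set
\begin{equation*}
m(V)=\sup_{x\in M,\ r>0}r^{-2}\int_{B_r(x)}V.
\end{equation*}

A class of square two produces a solution of \eqref{eq:sub} whose potential is bounded by a sum of two potentials, each too weak to support a solution alone. We will show that when $b_2$ is large, the two can be chosen to interact very little.

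\subsection{Concentration of self-dual harmonic forms}
We need two results from the structure theory of noncollapsed manifolds. Call a ball of radius $\rho$ \emph{$\delta$-Euclidean} if its pointed Gromov--Hausdorff distance to the ball $D_\rho\subset\R^4$ is at most $\delta\rho$.

\begin{enumerate}
\item[(A)] For each $\delta>0$ there is $\sigma=\sigma(\delta,v)\in(0,1)$ such that, in every ball of radius $r\le\pi$, the points $x$ for which $B_{\sigma r}(x)$ is not $\delta$-Euclidean have volume at most $\delta r^4$.
\item[(B)] For each small $\ve>0$ there is $\delta>0$ such that the following holds. If $\ric\ge0$ and $B_{100}(x)$ is $\delta$-Euclidean, then there is a harmonic map $h:B_{10}(x)\to\R^4$ that is a diffeomorphism onto its image and satisfies
\begin{equation*}
h(B_1(x))\subset D_2,\quad D_5\subset h(B_{10}(x)),\quad|dh|\le C,\quad\norm{e}_{L^2(B_{10}(x))}\le\ve,
\end{equation*}
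where $e$ is the norm of the matrix $\langle\nabla h_a,\nabla h_b\rangle-\delta_{ab}$.
\end{enumerate}

Statement (A) follows by compactness from Cheeger--Colding \cite{CC97}. Indeed, almost every point of a noncollapsed limit is regular, volume converges, and an almost Euclidean volume ratio persists at all smaller scales and makes the balls almost Euclidean. Statement (B) is the canonical Reifenberg theorem for harmonic splitting maps \cite[Theorem 7.10]{CJN21}.

\begin{proposition}\label{prop:sparse}
Let $\omega_1,\dots,\omega_k$ be $L^2$-orthonormal self-dual harmonic forms, and let $\Omega=(\omega_1,\dots,\omega_k)$, so that $|\Omega|^2=\sum_i|\omega_i|^2$. For every $\gamma>0$ there is $C_\gamma$, depending only on $\gamma$ and $v$, such that
\begin{equation*}
m(|\Omega|)\le\gamma\sqrt k+C_\gamma.
\end{equation*}
\end{proposition}

\begin{proof}
Orthonormality of two-forms is invariant under scaling. We first consider a rescaled ball as in (B), and prove that
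\begin{equation}\label{eq:local}
\int_{B_1(x)}|\Omega|\le C+C\ve^{1/4}A,\qquad A=\norm{\Omega}_{L^2(B_{10}(x))}.
\end{equation}
Orient $\R^4$ so that $h$ preserves orientation. Let $\Psi=(h^{-1})^*\Omega$, a closed $\R^k$-valued two-form on $D_5$, and let $\Psi^\pm$ be its Euclidean self-dual and anti-self-dual parts. If $\xi$ is a constant anti-self-dual form of unit norm, then the self-dual part of $h^*\xi$ has norm at most $Ce$. So $|\Omega\wedge h^*\xi|\le Ce|\Omega|$, and a change of variables gives
\begin{equation}\label{eq:minus}
\norm{\Psi^-}_{L^1(D_5)}\le C\ve A.
\end{equation}

Since $d\Psi=0$, we have $d^*\Psi^+=d^*\Psi^-$ in the Euclidean metric. The Hodge Laplacian of $\Psi^+$ is therefore $2d^+d^*\Psi^-$. Convolving with a fundamental solution cut off inside $D_1$, we obtain
\begin{equation*}
\Psi^+=\mathcal K(1_{D_4}\Psi^-)+\varphi*\Psi^+\quad\text{on }D_2,
\end{equation*}
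where $\mathcal K$ is a fixed Calder\'on--Zygmund operator and $\varphi\in C_c^\infty(D_1)$ is fixed. At a point of $D_2$, each form component of $\varphi*\Psi^+$ is a vector $(\int_M\omega_i\wedge\zeta)_{i=1}^k$, where $\zeta$ is a two-form supported in $B_{10}(x)$ with $|\zeta|\le C$. Bessel's inequality gives $|\varphi*\Psi^+|\le C$.

The operator $\mathcal K$ is of weak type $(1,1)$ on $\R^k$-valued functions, with a constant independent of $k$ \cite[Chapter II, Section 5]{St70}. By \eqref{eq:minus}, we have $|\Psi|\le C+\sqrt\ve A$ on $D_2$ outside a set of measure at most $C\sqrt\ve$. On $\{e\le1/2\}$ the differential of $h$ and its inverse are bounded, and $\{e>1/2\}$ has volume at most $4\ve^2$. Hence $|\Omega|\le C+C\sqrt\ve A$ on $B_1(x)$ outside a set of volume at most $C\sqrt\ve$. Applying the Cauchy--Schwarz inequality on this set proves \eqref{eq:local}.

Now consider a ball $B_r\subset M$, where we may assume that $r\le\pi$. Given $\ve$, choose $\delta\le\ve$ as in (B), choose $\sigma$ as in (A), and put $\rho=\sigma r/100$. Among the points $x\in B_r$ for which $B_{\sigma r}(x)$ is $\delta$-Euclidean, take a maximal $\rho$-separated set $x_1,\dots,x_n$. Then $n\le C(r/\rho)^4$, and the balls $B_{10\rho}(x_j)$ have bounded overlap. The balls $B_\rho(x_j)$ cover $B_r$ up to a set of volume at most $\delta r^4$. Since $\norm{\Omega}_2^2=k$, rescaling and summing \eqref{eq:local} gives
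\begin{align*}
\int_{B_r}|\Omega|&\le C\rho^2n+C\ve^{1/4}\rho^2\sqrt{nk}+(\delta r^4k)^{1/2}\\
&\le\left(C\sigma^{-2}+C\ve^{1/4}\sqrt k\right)r^2.
\end{align*}
It remains to choose $\ve$ with $C\ve^{1/4}\le\gamma$.
\end{proof}

The next lemma converts this estimate into an operator bound. Its proof is Hedberg's argument \cite{Hed72}, applied to the Green function of $-\Delta+2$.

\begin{lemma}\label{lem:morrey}
We have $\norm{T_V}^2\le C\,m(V)\norm{V}_2$.
\end{lemma}

\begin{proof}
Let $G_y$ solve $(-\Delta+2)G_y=4\pi^2\delta_y$. The heat kernel bounds of \cite{LY86} give $G_y\le Cd(y,\cdot)^{-2}$, and Manea's gradient estimate \cite{Man25} gives $|\nabla G_y|\le2G_y^{3/2}$. Let $\psi$ solve $(-\Delta+2)\psi=V$, and let $V^*$ be the Hardy--Littlewood maximal function of $V$. Summing over dyadic annuli inside and outside $B_r(x)$, we find for every $r>0$ that
\begin{equation*}
\psi(x)+|\nabla\psi|(x)\le C\int_M\frac{V(y)}{d(x,y)^3}\,dy\le CrV^*(x)+\frac{C\,m(V)}{r}.
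\end{equation*}
Optimizing in $r$ gives $\psi+|\nabla\psi|\le C(m(V)V^*)^{1/2}$. By the maximal inequality, $\norm{\psi}_4+\norm{\nabla\psi}_4\le C(m(V)\norm{V}_2)^{1/2}$. Finally, \eqref{eq:ilias} yields
\begin{equation*}
\int_MVu^2=2\int_M\left(u\langle\nabla u,\nabla\psi\rangle+\psi u^2\right)\le C\left(\norm{\psi}_4+\norm{\nabla\psi}_4\right)Q(u).\qedhere
\end{equation*}
\end{proof}

\subsection{The bound on the second Betti number}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $k=b_2(M)$, and assume that $k\ge2$. By Donaldson's theorem there are $L^2$-orthonormal self-dual harmonic forms $\omega_1,\dots,\omega_k$ with integral periods. Set
\begin{equation*}
V_i=\frac{S}{\sqrt3}|\omega_i|,\qquad T_i=T_{V_i},\qquad\kappa=\frac1{\sqrt{3v}}<1.
\end{equation*}
By \eqref{eq:ilias} and H\"older's inequality, $\norm{T_i}\le\kappa$.

For $j\ge2$, choose a line bundle $L$ with a unitary connection of curvature $-2\pi i(\omega_1+\omega_j)$. By the index theorem (see \cite{AHS78,FS84}), the operator
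\begin{equation*}
d^*\oplus d^-:\Omega^1(L)\to\Omega^0(L)\oplus\Omega^2_-(L)
\end{equation*}
has complex index $c_1(L)^2-(1-b_1+b_2^-)$. Here $c_1(L)^2=2$ and $b_1=b_2^-=0$, so there is a nonzero form $a$ in the kernel. We apply \eqref{eq:sub} with $\lambda=3$ and \eqref{eq:cacc} with $\chi=1$. The function $u=|a|^{2/3}$ then satisfies $Q(u)\le\int_M(V_1+V_j)u^2$, and hence
\begin{equation}\label{eq:pair}
\norm{T_1+T_j}\ge1\quad\text{for }j=2,\dots,k.
\end{equation}

Put $\tau=(1-\kappa)/2$, and let $P$ be the spectral projection of $T_1$ for the eigenvalues greater than $\tau$. Its rank is the number of negative eigenvalues of $-\Delta+2-V_1/\tau$. The Cwikel--Lieb--Rozenblum inequality holds with a constant depending only on the constant in \eqref{eq:ilias} \cite{LS97}. Therefore
\begin{equation*}
\operatorname{rank}P\le C\tau^{-2}\norm{V_1}_2^2\le N_0,
\end{equation*}
where $N_0$ depends only on $v$.

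Non-negative operators $X$ and $Z$ satisfy
\begin{equation*}
\norm{X+Z}\le\max\{\norm{X},\norm{Z}\}+\norm{Z^{1/2}X^{1/2}}.
\end{equation*}
To see this, write $X+Z=R^*R$ with $Ru=(X^{1/2}u,Z^{1/2}u)$, and split $RR^*$ into its diagonal and off-diagonal blocks. Since $T_1\le\tau I+\kappa P$, inequality \eqref{eq:pair} gives
\begin{equation*}
1\le\tau+\kappa+\norm{T_j^{1/2}P}.
\end{equation*}
Thus $\tr(PT_jP)\ge\norm{T_j^{1/2}P}^2\ge\tau^2$ for every $j\ge2$. Let $\overline V=\frac1k\sum_iV_i$. Averaging over $j$, we obtain
\begin{equation}\label{eq:lower}
\frac{\tau^2}{2}\le\tr(PT_{\overline V}P)\le N_0\norm{T_{\overline V}}.
\end{equation}

On the other hand, $\overline V\le C|\Omega|/\sqrt k$ and $\norm{\overline V}_2\le C$. Proposition \ref{prop:sparse} and Lemma \ref{lem:morrey} give
\begin{equation*}
\norm{T_{\overline V}}^2\le C\left(\gamma+\frac{C_\gamma}{\sqrt k}\right).
\end{equation*}
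Fix $\gamma$ so that $C\gamma\le\tau^4/(8N_0^2)$. Comparison with \eqref{eq:lower} then bounds $k$ in terms of $v$.

Finally, Bishop's inequality on the universal cover gives $|\pi_1(M)|\le2$. Closed oriented four-manifolds with a given finite fundamental group and a given Euler characteristic have finitely many homeomorphism types \cite{Fr82,HK88}. Since $\chi(M)=2+k$, the last assertion follows.
\end{proof}

\end{document}
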